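\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{TheoAone}{Theorem A1}
\newtheorem*{TheoAtwo}{Theorem A2}
\newtheorem*{TheoBone}{Theorem B1}
\newtheorem*{TheoBtwo}{Theorem B2}
\newtheorem*{Cuculescu}{Cuculescu's inequality}
\newtheorem*{JungeXu}{Junge-Xu maximal theorem}
\newtheorem*{Factorization}{Calder\'on-Zygmund factorization}
\newtheorem*{Splitting}{Row/column splitting}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Littlewood-Paley inequalities for Markov operators]
{Weak type Littlewood-Paley inequalities for all symmetric Markov operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
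\tableofcontents

\section*{Introduction}

The Littlewood-Paley theory of Markov operators goes back to the square
function $(\sum_m m|\Gamma_m f|^2)^{1/2}$, which Stein \cite{St1} used to
compare the powers of a self-adjoint operator $T$ with its ergodic averages:
$$\Sigma_m f=\frac1{m+1}\sum_{k=0}^m T^kf,\qquad
\Gamma_m f=\Sigma_m f-\Sigma_{m-1}f=\frac1m\big(T^mf-\Sigma_m f\big).$$
For $1<p<\infty$ this theory needs no geometry, either on measure spaces
\cite{St2} or on von Neumann algebras \cite{JLX,JX}. At $p=1$ part of it breaks
down, since $T^mf$ may diverge almost everywhere \cite{Or}. Weak type $(1,1)$
bounds for noncommutative square functions have been obtained for martingales
\cite{PR,Ra} and for operator-valued functions, where the Calder\'on-Zygmund
decomposition of \cite{Pa} is available \cite{Ca,HLX,HX,MP}.

In \cite[Section 1.3]{MP}, Mei and Parcet asked whether Stein's square function
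is of weak type $(1,1)$ when $T$ has Rota's dilation property. They proved the
corresponding martingale inequality. They also observed that it does not
descend to $T$, because the conditional expectation in the dilation does not
preserve supports, and identified a pseudo-localization estimate as the missing
ingredient. We answer their question affirmatively, using neither a dilation
nor a localization hypothesis. We also find the exact order of differentiation
up to which weak type Littlewood-Paley inequalities hold in this generality.

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace
$\tau$. A \emph{symmetric Markov operator} is a normal unital completely
positive map $T:\M\to\M$ such that $\tau(T(x)y)=\tau(xT(y))$ for $x,y\ge0$. It
preserves $\tau$ and is a contraction on every $L_p(\M)$. For a family $y$ of
measurable operators indexed by a measure space $(\Omega,\mu)$, put
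$$\|y\|_{L_{1,\infty}(\M;L^2_{rc}(\mu))}=\inf_{y=y_r+y_c}
\Big\|\Big(\int y_ry_r^*\,d\mu\Big)^{\frac12}\Big\|_{1,\infty}
+\Big\|\Big(\int y_c^*y_c\,d\mu\Big)^{\frac12}\Big\|_{1,\infty},$$
where $\|x\|_{1,\infty}=\sup_{\lambda>0}\lambda\,\tau\{|x|>\lambda\}$. For the
counting measure we write $\ell^2_{rc}$. The symbol $\lesssim$ hides an
absolute constant.

\begin{TheoAone}
Let $T$ be a symmetric Markov operator with nonnegative spectrum on $L_2(\M)$.
Then every $f\in L_1(\M)$ satisfies
$$\big\|(\sqrt m\,\Gamma_m f)_{m\ge1}\big\|_{L_{1,\infty}(\M;\ell^2_{rc})}
+\big\|(T^{2^{k+1}}\!f-T^{2^k}\!f)_{k\ge0}\big\|_{L_{1,\infty}(\M;\ell^2_{rc})}
\lesssim\|f\|_1.$$
\end{TheoAone}

Rota's property exhibits $T$ as the compression of an orthogonal projection, so
it implies the spectral condition. Some such condition is needed: if
$Tf=-f\ne0$, then $\sum_m m|\Gamma_mf|^2$ diverges.

The estimate for $\Gamma_m$ follows from a regularity theorem in the time
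variable. From now on $(S_t)_{t\ge0}$ denotes either the family
$S_t=T^{\lfloor t\rfloor}$, with $T$ as in Theorem A1, or a weak$^*$ continuous
semigroup $S_t=e^{-tA}$ of symmetric Markov operators. We call these the
discrete and the continuous case.

\begin{TheoAtwo}
If $0<\alpha<\frac12$ and $f\in L_1(\M)$, then
$$\Big\|\Big(\frac sr\Big)^{\alpha}\big(S_{s+r}f-S_sf\big)
\Big\|_{L_{1,\infty}(\M;L^2_{rc}(\R_+^2,\frac{ds\,dr}{sr}))}
\le c_\alpha\|f\|_1.$$
In the continuous case we also have, for $f\in L_1(\M)\cap L_2(\M)$,
$$\big\|(tA)^\alpha S_tf\big\|_{L_{1,\infty}(\M;L^2_{rc}(\R_+,\frac{dt}t))}
\le c_\alpha\|f\|_1.$$
The constant depends only on $\alpha$. For every $\alpha\ge\frac12$, both
inequalities fail for the Ornstein-Uhlenbeck semigroup on the real line.
\end{TheoAtwo}

Let us compare these statements with the closest earlier results, which are
commutative. Li, Li and Li \cite{LLL} proved a universal weak type bound for the
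Poisson $g$-function of a complete Riemannian manifold. They combine an energy
identity with the weak type of the Poisson maximal function, and by \cite{Or}
the latter has no analog for a general $S_t$. Spector and Stockdale \cite{SS}
used partial balayage to prove a dimension-free estimate for the Mellin
transform in time of the Euclidean heat flow. That estimate essentially
contains the positive part of Theorem A2 for the scalar heat semigroup on
$\R^n$, and the exponent $\frac12$ already appears in it. Other uses of
balayage at the endpoint can be found in \cite{BHV,OSS}, and square functions
of certain convolution powers are treated in \cite{HR}.

Balayage, like the decompositions of Gundy and Calder\'on-Zygmund, splits $f$
into a sum and exploits the support of the bad part. We instead \emph{factor}
the evolution along a grid of times,
$$S_tf=\Phi_t\,(g_t+b_t)\,\Phi_t.$$
Here $g_t$ is bounded, $b_t$ is summable in $L_1$ over the grid, and $\Phi_t$
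is bounded on the range of a fixed large projection. The weight $\Phi_t$ is
constructed backwards in time. Operator convexity of $x\mapsto x^{-1}$ makes
the weighted mass of $S_tf$ monotone, and the gap in this convexity inequality
controls the error in commuting the weight with the evolution. That is our
substitute for pseudo-localization. To state what it gives, consider the grids
$$\G_\ell=\big\{2^k(1+i2^{-\ell}) : k\in\Z,\ 0\le i<2^\ell\big\},
\qquad \ell\ge0,$$
and write $t^+$ for the successor of $t$ in $\G_\ell$.

\begin{TheoBone}
Let $\eps>0$, $\ell\ge0$, $f\in L_1(\M)$ and $\lambda>0$. There is a projection
$q\in\M$ such that, with $K=c_\eps2^{\eps\ell}$,
$$\lambda\,\tau(\1-q)\le K\|f\|_1,\qquad
\sup_{t\in\G_\ell}\|q\,S_tf\,q\|_\infty\le K\lambda,$$
$$\sum_{t\in\G_\ell}\big\|q\,(S_{t^+}f-S_tf)\,q\big\|_2^2\le K\lambda\|f\|_1.$$
\end{TheoBone}

The grid has $2^\ell$ points in each dyadic interval, while the constant grows
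more slowly than any power of $2^\ell$. This allows us to reach all times by
chaining. The same argument shows that, for symmetric operators, Yeadon's
maximal ergodic theorem \cite{Ye} holds simultaneously for all weights in
$L_p$.

\begin{TheoBtwo}
Let $1<p<\infty$, $f\in L_1(\M)$ and $\lambda>0$. There is a projection $q$
with $\lambda\,\tau(\1-q)\le c_p\|f\|_1$ such that
$$\Big\|q\Big(\frac1t\int_0^t\kappa(s)S_sf\,ds\Big)q\Big\|_\infty
\le\lambda\Big(\frac1t\int_0^t|\kappa(s)|^p\,ds\Big)^{\frac1p}$$
for all $t>0$ and all $\kappa\in L_p(0,t)$.
\end{TheoBtwo}

The factorization is constructed in Section \ref{S1}. In Section \ref{S2} we
deduce the four theorems and discuss examples and limitations. Appendix A
contains the passage from two-sided compressions to row and column square
functions.

\numberwithin{equation}{section}

\section{A Calder\'on-Zygmund factorization}\label{S1}

We shall use two known maximal inequalities. The first is from \cite{Cu} and
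the second from \cite[Section 5]{JX}.

\begin{Cuculescu}
Let $(\mathsf E_m)$ be the trace preserving conditional expectations of an
increasing filtration and let $x\in L_1$ be positive. There is a projection $Q$
with $\tau(\1-Q)\le\|x\|_1$ and $Q\,\mathsf E_m(x)\,Q\le\1$ for all $m$.
\end{Cuculescu}

\begin{JungeXu}
Let $1<p<\infty$ and let $x\in L_p(\M)$ be positive. There is $z\in L_p(\M)$
with $S_tx\le z$ for all $t$ and $\|z\|_p\le c_p\|x\|_p$, where $c_p$ depends
only on $p$.
\end{JungeXu}

Fix $\ell\ge0$ and set $N=2^\ell$ and $\nu=\ell+1$. We write $x\preceq y$ when
$x\le c\,\nu^c\,y$ for an absolute constant $c$. A \emph{segment} is a finite
string $t_0<\dots<t_n$ of consecutive points of $\G_\ell$ in the continuous
case, and of $\G_\ell\cap\Z$ in the discrete case.

\begin{Factorization}
Let $\eps>0$, let $t_0<\dots<t_n$ be a segment and let $f\in L_1(\M)\cap\M$ be
positive. There are positive operators $\Phi_i,g_i,b_i\in\M$ and a projection
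$q_0\in\M$ such that
$$S_{t_i}f=\Phi_i(g_i+b_i)\Phi_i\qquad(0\le i\le n)$$
and
\begin{itemize}
\item[i)] $\|g_i\|_\infty\preceq1$ and $\sum_i\|b_i\|_1\preceq\|f\|_1$,
\item[ii)] $\|\Phi_iq_0\|_\infty\preceq1$ and
$\tau(\1-q_0)\le c_\eps N^\eps\|f\|_1$,
\item[iii)] $\sum_i\|\Phi_{i+1}-\Phi_i\|_2^2+\sum_i\|g_{i+1}-g_i\|_2^2
\preceq\|f\|_1$.
\end{itemize}
\end{Factorization}

We first record what is needed about segments. Define $k(i)$ by
$2^{k(i)}\le t_i<2^{k(i)+1}$. Each value of $k(\cdot)$ is taken at most $N$
times, the gaps $t_{i+1}-t_i$ are nondecreasing, and
$t_{i+1}-t_i\le2^{k(i)}$. Call a pair $i<j$ \emph{near} if
$k(j)\le k(i)+\nu$, and \emph{far} otherwise. Near pairs satisfy
$j-i<(\nu+1)N$. Put $\sigma_{ij}=2^{k(i)+1-k(j)}$ for far pairs and
$\sigma_{ij}=0$ for all other $i,j$. Summing a geometric series gives
\begin{equation}\label{schur}
\sup_i\sum_j\sigma_{ij}\le1,\qquad\sup_j\sum_i\sigma_{ij}\le1.
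\end{equation}
Moreover, $\theta^s-\theta^t\le(t-s)/t$ for $\theta\in[0,1]$ and $0\le s<t$. So
the spectral theorem yields
\begin{equation}\label{spectral}
\|S_s-S_t\|_{L_2\to L_2}\le\frac{t-s}t,
\end{equation}
where $s,t$ are integers in the discrete case.

\subsection{The stopping procedure}

The construction is modeled on Cuculescu's and on the filling scheme of Chacon
and Ornstein \cite{CO}. The difference is that mass above the threshold is
discounted by a weight instead of being removed.

Write $u_i=S_{t_i}f$ and $R_i=S_{t_{i+1}-t_i}$, so that $u_{i+1}=R_iu_i$. The
letter $a$ runs over the $\nu$ numbers $1,2,4,\dots,N$. For $U\ge0$ we set
$C_a(U)=(\1+U/a)^{-1}$. Starting from $U_n=0$, define by downward induction
$$x_{i,a}=\frac1a\,C_a(U_i)\,u_i\,C_a(U_i),\qquad
e_i=\bigvee_a\chi_{(1,\infty)}(x_{i,a}),\qquad U_{i-1}=R_{i-1}(U_i+e_i).$$
All these operators are positive and belong to $L_1(\M)\cap\M$, and
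\begin{equation}\label{potential}
U_i=\sum_{j>i}S_{t_j-t_i}e_j.
\end{equation}
Put $\mu_i=\sum_a\tau(x_{i,a}e_i)$. By the definition of $e_i$, both
$\tau(e_i)$ and $\sum_a\tau((x_{i,a}-\1)_+)$ are at most $\mu_i$.

\begin{lemma}\label{mass}
We have $\beta:=\sum_i\tau(e_i)\le\sum_i\mu_i\le2\nu\|f\|_1$.
\end{lemma}

\begin{proof}
Fix $a$ and let $C=C_a(U_i)$. Since $0\le C\le\1$, the resolvent identity gives
$$C-C_a(U_i+e_i)=Ce_i(a+e_iCe_i)^{-1}e_iC\ge\frac1{2a}\,Ce_iC.$$
Hence
$$\tau\big(u_iC_a(U_i)\big)-\tau\big(u_iC_a(U_i+e_i)\big)
\ge\tfrac12\,\tau(x_{i,a}e_i).$$
By symmetry and Choi's inequality $R(W^{-1})\ge R(W)^{-1}$ for unital positive
maps \cite{Ch},
$$\tau\big(u_iC_a(U_i+e_i)\big)=\tau\big(u_{i-1}R_{i-1}(C_a(U_i+e_i))\big)
\ge\tau\big(u_{i-1}C_a(U_{i-1})\big).$$
These inequalities telescope down from $\tau(u_nC_a(0))=\|f\|_1$. Thus
$\sum_i\tau(x_{i,a}e_i)\le2\|f\|_1$, and we sum over $a$.
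\end{proof}

To treat all $a$ together we pass to $\N=\mathbb M_\nu\otimes\M$, with the trace
$\varphi=\mathrm{Tr}\otimes\tau$, and we keep the name $R_i$ for
$id\otimes R_i$. Let
$$\mathbf u_i=\Big[\frac{u_i}{\sqrt{aa'}}\Big]_{a,a'},\qquad
W_i=\mathrm{diag}\Big(\1+\frac{U_i}a\Big),\qquad
V_i=\mathrm{diag}\Big(\1+\frac{U_i+e_i}a\Big).$$
Then $\mathbf u_i\ge0$, $\varphi(\mathbf u_i)\le2\|f\|_1$,
$\mathbf u_{i+1}=R_i\mathbf u_i$ and $W_i=R_iV_{i+1}$. We split
$$X_i=W_i^{-1}\mathbf u_iW_i^{-1}=G_i+H_i,\qquad G_i=\min(X_i,\nu),\quad
H_i=(X_i-\nu)_+.$$
The diagonal entries of $X_i$ are the $x_{i,a}$, and a positive $\nu\times\nu$
matrix is at most $\nu$ times its diagonal. So
$X_i-\nu\le\nu\,\mathrm{diag}((x_{i,a}-\1)_+)$, which implies
\begin{equation}\label{excess}
\varphi(H_i)\le\nu\mu_i.
\end{equation}
Let $g_i$ and $b_i$ be the sums of all the entries of $G_i$ and of $H_i$
respectively, and put
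$$\Phi_i=\phi(U_i),\qquad
\phi(s)=\Big(\sum_a\frac{\sqrt a}{a+s}\Big)^{-1}.$$
The entries of $X_i$ add up to $\Phi_i^{-1}u_i\Phi_i^{-1}$, so
$u_i=\Phi_i(g_i+b_i)\Phi_i$. We have $0\le g_i\le\nu^2$, $b_i\ge0$ and
$\|b_i\|_1\le\nu\varphi(H_i)$. Property i) now follows from \eqref{excess} and
Lemma \ref{mass}.

\subsection{The exceptional projection}

Property ii) is a one-sided bound. For increasing sequences such bounds are
available in $L_1$.

\begin{lemma}\label{onesided}
Let $y_1,\dots,y_n\in L_1(\M)\cap\M$ be positive with
$\sum_j\tau(y_j)\le\beta$. There is a projection $q$ with $\tau(\1-q)\le2\beta$
and $\|(y_1+\dots+y_m)q\|_\infty\le1$ for all $m$.
\end{lemma}

\begin{proof}
Consider the row $\rho=(y_1^{1/2},\dots,y_n^{1/2})$ and the projection $\Pi_m$
onto the first $m$ coordinates, so that $y_1+\dots+y_m=\rho\Pi_m\rho^*$. Let
$\mathsf E_m$ be the conditional expectation on $\mathbb M_n\otimes\M$ which
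keeps the upper left $m\times m$ corner and the rest of the diagonal. Since
$\Pi_m\rho^*\rho\Pi_m\le\mathsf E_m(\rho^*\rho)$, Cuculescu's inequality gives
a projection $Q$ with $\|\rho\Pi_mQ\|_\infty\le1$ for all $m$, whose complement
has trace at most $\beta$. The right support $w\in\M$ of the column
$(\1-Q)\rho^*$ then satisfies $\tau(w)\le\beta$. Take
$q=(\1-w)\wedge\chi_{[0,1]}(\rho\rho^*)$. Then
$\rho\Pi_m\rho^*q=(\rho\Pi_mQ)(\rho^*q)$ is a product of two contractions.
\end{proof}

For fixed $i$, we split \eqref{potential} as $U_i=P_i+F_i+E_i$, where
$$P_i=\sum_{\text{near}}S_{t_j-t_i}e_j,\qquad
F_i=\sum_{\text{far}}S_{t_j}e_j,\qquad
E_i=\sum_{\text{far}}\big(S_{t_j-t_i}-S_{t_j}\big)e_j.$$

\noindent\textbf{The term $F_i$.} These are partial sums of the positive
sequence $S_{t_n}e_n$, $S_{t_{n-1}}e_{n-1},\dots$ Lemma \ref{onesided} gives a
projection $q_F$ with $\|F_iq_F\|_\infty\le1$ and $\tau(\1-q_F)\le2\beta$.

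\medskip
\noindent\textbf{The term $E_i$.} By \eqref{spectral} we have
$\|E_i\|_2\le\sum_j\sigma_{ij}\|e_j\|_2$. Schur's test and \eqref{schur} give
$\sum_i\|E_i\|_2^2\le\beta$. So $q_E=\bigwedge_i\chi_{[0,1]}(|E_i|)$ satisfies
$\|E_iq_E\|_\infty\le1$ and $\tau(\1-q_E)\le\beta$.

\medskip
\noindent\textbf{The term $P_i$.} Let $p=1+\eps/2$. By the Junge-Xu theorem
there are $z_j$ with $S_te_j\le z_j$ for all $t$ and
$\|z_j\|_p\le c_p\tau(e_j)^{1/p}$. Then $P_i\le Z_{k(i)}$, where
$Z_k=\sum_{k\le k(j)\le k+\nu}z_j$. This sum has at most $(\nu+1)N$ terms and
each $j$ occurs for $\nu+1$ values of $k$. The triangle and H\"older
inequalities give
$$\sum_k\|Z_k\|_p^p\le c_p^p\,(\nu+1)^pN^{p-1}\beta\le c_\eps N^\eps\|f\|_1.$$
This also bounds $\tau(\1-q_P)$ for $q_P=\bigwedge_k\chi_{[0,1]}(Z_k)$. We have
$q_PP_iq_P\le\1$. Since $0\le P_i\le(\nu+1)N$, it follows that
$q_PP_i^2q_P\le(\nu+1)N$.

\medskip
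\noindent\textbf{Conclusion.} The projection $q_0=q_F\wedge q_E\wedge q_P$
satisfies the trace bound in ii), and
$$q_0U_iq_0\le3,\qquad q_0U_i^2q_0\le2(\nu+1)N+8.$$
The factor $N$ is absorbed thanks to the use of several values of $a$. Indeed,
$$\phi(s)^2\le\min_a\frac{(a+s)^2}a\le8\Big(1+s+\frac{s^2}N\Big),$$
as we see by taking $a=1$ if $s\le1$, $a\in[s,2s)$ if $1<s\le N$, and $a=N$ if
$s>N$. Therefore $\|\Phi_iq_0\|_\infty^2\lesssim\nu$, and ii) is proved.

\subsection{Oscillation of the factors}

We begin with $\Phi_i$. By \eqref{potential} and \eqref{spectral},
$$\|U_{i+1}-U_i\|_2\le\sum_{j>i}\frac{t_{i+1}-t_i}{t_j-t_i}\,\|e_j\|_2.$$
The coefficient is at most $1/(j-i)$ for near pairs, because the gaps are
nondecreasing, and at most $\sigma_{ij}$ for far pairs. Its row and column sums
are thus at most $2+\log((\nu+1)N)\lesssim\nu$, and Schur's test gives
$\sum_i\|U_{i+1}-U_i\|_2^2\lesssim\nu^2\beta$. Differentiation shows that
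$0\le\phi'\le1$. A $1$-Lipschitz function of self-adjoint operators is
$1$-Lipschitz for the $L_2$ norm, so
$\sum_i\|\Phi_{i+1}-\Phi_i\|_2^2\preceq\|f\|_1$.

For $g_i$ we have to move the weight across $R_i$. The next lemma estimates the
resulting error by the gap $D$ in Choi's inequality.

\begin{lemma}\label{step}
Let $R$ be a symmetric Markov operator on $(\N,\varphi)$. Let $\mathbf u$ and
$V-\1$ be positive elements of $L_1(\N)\cap\N$. Put
$$W=RV,\qquad D=R(V^{-1})-W^{-1}\ge0,\qquad d=\varphi(\mathbf uD),$$
and write $X=W^{-1}\mathbf uW^{-1}=G+H$ with $G=\min(X,\nu)$. For self-adjoint
$z\in L_2(\N)\cap\N$, let $\mathcal E(z)=\|z\|_2^2-\|Rz\|_2^2$. Then
$$\big|\varphi\big(z\,[V^{-1}R(\mathbf u)V^{-1}-RG]\big)\big|
\le2\sqrt{\nu d\,\mathcal E(z)}
+3\nu\|z\|_\infty\big(d+\varphi(H)+\varphi(D)\big).$$
\end{lemma}

\begin{proof}
We work in the Stinespring bimodule of $R$. On the span of the tensors
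$y\otimes w$, with $y,w\in\N$ and at least one of them in $L_2(\N)$, set
$$\langle y\otimes w,y'\otimes w'\rangle=\varphi\big(w^*R(y^*y')w'\big).$$
By complete positivity this form is positive semidefinite. Left multiplication
on the first leg and right multiplication on the second leg by $z\in\N$ have
norm at most $\|z\|_\infty$. Put
$$\xi=\1\otimes X^{\frac12},\qquad\zeta=V^{-1}\otimes WX^{\frac12},\qquad
\theta=\zeta-\xi.$$
By symmetry of $R$ we have $\langle\xi,z\xi\rangle=\varphi(z\,RX)$ and
$\langle\zeta,z\zeta\rangle=\varphi(z\,V^{-1}R(\mathbf u)V^{-1})$. So the
quantity to be estimated is
\begin{equation}\label{three}
\varphi(z\,RH)+\langle\theta,z\theta\rangle
+2\,\mathrm{Re}\,\langle z\xi,\theta\rangle.
\end{equation}
We need two facts about $\theta$. First, since $V\ge\1$ and $RV=W$,
\begin{equation}\label{theta1}
\|\theta\|^2\le\langle\theta,V\theta\rangle
=\varphi\big(X\,[WR(V^{-1})W-2W+RV]\big)=\varphi(XWDW)=d.
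\end{equation}
Second, $R(V^{-1})W-\1=DW$, so for $w\in L_2(\N)\cap\N$
\begin{equation}\label{theta2}
|\langle\1\otimes w,\theta\rangle|=\big|\varphi(w^*DWX^{\frac12})\big|
\le\sqrt d\,\|D^{\frac12}w\|_2.
\end{equation}
By \eqref{theta1}, the first two terms in \eqref{three} contribute at most
$\|z\|_\infty(\varphi(H)+d)$. For the third one we write
$$z\xi=z\otimes(X^{\frac12}-G^{\frac12})
+(z\otimes\1-\1\otimes Rz)\,G^{\frac12}+\1\otimes(Rz)G^{\frac12}.$$
The first vector has norm at most $\|z\|_\infty\varphi(H)^{1/2}$, because
$(X^{1/2}-G^{1/2})^2\le H$. The second has norm at most
$(\nu\mathcal E(z))^{1/2}$, because
$\|z\otimes\1-\1\otimes Rz\|^2=\mathcal E(z)$. We use \eqref{theta1} for these
two vectors and \eqref{theta2} for the last one. This gives
$$|\langle z\xi,\theta\rangle|\le\sqrt d\,\Big(\|z\|_\infty\sqrt{\varphi(H)}
+\sqrt{\nu\mathcal E(z)}+\|z\|_\infty\sqrt{\nu\varphi(D)}\Big),$$
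and the lemma follows from $2\sqrt{st}\le s+t$.
\end{proof}

For $0\le i<n$ we apply the lemma to $(R_i,\mathbf u_i,V_{i+1})$, and we denote
the resulting objects by $D_i$, $d_i$ and $\mathcal E_i$. Since
$V_{i+1}^{-1}\le W_{i+1}^{-1}$,
\begin{align*}
d_i&=\varphi(\mathbf u_{i+1}V_{i+1}^{-1})-\varphi(\mathbf u_iW_i^{-1})
\le\varphi(\mathbf u_{i+1}W_{i+1}^{-1})-\varphi(\mathbf u_iW_i^{-1}),\\
\varphi(D_i)&=\varphi(\1-W_i^{-1})-\varphi(\1-V_{i+1}^{-1})
\le\varphi(\1-W_i^{-1})-\varphi(\1-W_{i+1}^{-1}).
\end{align*}
Both bounds telescope, so $\sum_id_i\le2\|f\|_1$ and
$\sum_i\varphi(D_i)\le\varphi(W_0-\1)\le2\beta$. Together with \eqref{excess}
and Lemma \ref{mass}, this shows that
$$\delta_i=d_i+\varphi(D_i)+\varphi(H_i)+\varphi(H_{i+1})+\tau(e_{i+1})
\quad\text{satisfies}\quad\sum_i\delta_i\preceq\|f\|_1.$$

Next we replace $V_{i+1}$ by $W_{i+1}$. The operator
$Y=V_{i+1}^{-1}(V_{i+1}-W_{i+1})$ is a contraction with
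$\|Y\|_1\le2\tau(e_{i+1})$, and
$$V_{i+1}^{-1}\mathbf u_{i+1}V_{i+1}^{-1}=(\1-Y)X_{i+1}(\1-Y)^*.$$
The $L_1$ distance from this operator to $G_{i+1}$ is at most
$$3\|YX_{i+1}\|_1+\varphi(H_{i+1})\le3\nu\|Y\|_1+4\varphi(H_{i+1})
\preceq\delta_i.$$
Thus Lemma \ref{step} shows that $r_i=G_{i+1}-R_iG_i$ satisfies
\begin{equation}\label{test}
|\varphi(zr_i)|\preceq\sqrt{\delta_i\,\mathcal E_i(z)}+\delta_i\|z\|_\infty
\end{equation}
for all self-adjoint $z\in L_2(\N)\cap\N$.

We use \eqref{test} twice. For $z=r_i$ we have $\|z\|_\infty\le\nu$ and
$\mathcal E_i(z)\le\|r_i\|_2^2$, whence $\|r_i\|_2^2\preceq\delta_i$. For
$z=R_iG_i$ the spectral theorem gives $\mathcal E_i(z)\le\mathcal E_i(G_i)$,
whence
$|\varphi(r_i\,R_iG_i)|\preceq(\delta_i\mathcal E_i(G_i))^{1/2}+\delta_i$. Insert
both estimates in the identity
$$\mathcal E_i(G_i)=\|G_i\|_2^2-\|G_{i+1}\|_2^2+2\varphi(r_i\,R_iG_i)
+\|r_i\|_2^2,$$
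absorb half of $\mathcal E_i(G_i)$ on the left and sum over $i$. Since
$\|G_0\|_2^2\le\nu\varphi(X_0)\le2\nu\|f\|_1$, we obtain
$$\sum_i\mathcal E_i(G_i)\preceq\|f\|_1.$$
Finally, the spectrum of $R_i$ lies in $[0,1]$, so
$\|G_i-R_iG_i\|_2^2\le\mathcal E_i(G_i)$. Therefore
$$\sum_i\|g_{i+1}-g_i\|_2^2\le\nu^2\sum_i\|G_{i+1}-G_i\|_2^2
\le2\nu^2\sum_i\big(\|r_i\|_2^2+\mathcal E_i(G_i)\big)\preceq\|f\|_1.$$
This proves iii) and completes the construction. \qed

\section{Square and maximal functions}\label{S2}

\subsection{The estimate on a grid}

We prove Theorem B1. Since $\eps$ is arbitrary, a fixed power of a constant
$c_\eps N^\eps$ may be replaced by another such constant, and we denote all of
them by $K$. Assume first that $f\in L_1(\M)\cap\M$ is positive. By homogeneity
we may take $\lambda=1$.

Given a segment, apply the factorization and put
$$b_i'=q_0\Phi_ib_i\Phi_iq_0,\qquad
q=q_0\wedge\bigwedge_i\chi_{[0,1]}(b_i').$$
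By i) and ii) we have $\sum_i\tau(b_i')\le K\|f\|_1$, and so
$\tau(\1-q)\le K\|f\|_1$. Moreover,
$$q\,S_{t_i}f\,q=q\Phi_ig_i\Phi_iq+qb_i'q.$$
Both terms are bounded by $K$. The second one lies between $0$ and $\1$, so
$\|qb_i'q\|_2^2\le\tau(b_i')$. The increments of the first one have $L_2$ norm
at most $K(\|g_{i+1}-g_i\|_2+\|\Phi_{i+1}-\Phi_i\|_2)$. By iii), the three
inequalities of Theorem B1 hold on the segment.

Now exhaust the grid, or its integer points in the discrete case, by an
increasing sequence of segments with projections $q^{(m)}$. Let $w$ be a
weak$^*$ cluster point of $(q^{(m)})$. Then $\tau(\1-w)\le K\|f\|_1$ and
$\|(S_tf)^{1/2}w\|_\infty^2\le K$ for all these $t$. Hence
$q'=\chi_{[1/2,1]}(w)$ satisfies $\tau(\1-q')\le2K\|f\|_1$ and
$q'S_tf\,q'\le4K$. By the spectral theorem,
$\sum_{t\in\G_\ell}\|S_{t^+}f-S_tf\|_2^2\le\|f\|_2^2$. So for large $m$ the
increments between these points which are not covered by the $m$-th segment
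contribute at most $\|f\|_1$, and we take $q=q'\wedge q^{(m)}$.

In the discrete case one value and one nonzero increment along $\G_\ell$
remain, namely $f$ and $Tf-f$. We replace $q$ by $q\wedge\chi_{[0,1]}(f)$ and
use $\|x\|_2^2\le\|x\|_1\|x\|_\infty$.

Finally, every $f\in L_1(\M)$ is a combination of four positive operators. A
positive $f$ is a sum $\sum_{m\ge0}f_m$ of bounded positive operators with
$\|f_m\|_1\le4^{-m}\|f\|_1$. Apply the result to $f_m$ at the level
$2^{-m}\lambda$, take the infimum of the resulting projections and use the
triangle inequality. \qed

\subsection{Weak type $(1,1)$ boundedness}

We prove Theorems A1 and A2. By Appendix A, a family $y$ has norm
$\lesssim c\|f\|_1$ in $L_{1,\infty}(\M;L^2_{rc}(\mu))$ as soon as, for each
$\lambda>0$, some projection $q$ satisfies
\begin{equation}\label{goal}
\lambda\,\tau(\1-q)\le c\|f\|_1,\qquad
\int\|qyq\|_2^2\,d\mu\le c\lambda\|f\|_1.
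\end{equation}
For the dyadic differences in Theorem A1, this is Theorem B1 with $\ell=0$. For
the other square functions we use Kolmogorov's chaining.

Fix $\eps>0$. Apply Theorem B1 to each $\G_\ell$ at the level
$2^{2\eps\ell}\lambda$ and let $q$ be the infimum of the resulting projections.
Then $\lambda\,\tau(\1-q)\le c_\eps\|f\|_1$. The function
$v(t)=q\,S_tf\,q$ satisfies
\begin{equation}\label{increments}
\sup_k\|v(2^k)\|_\infty\le c_\eps\lambda,\quad
J_\ell^2:=\sum_{t\in\G_\ell}\|v(t^+)-v(t)\|_2^2
\le c_\eps2^{3\eps\ell}\lambda\|f\|_1.
\end{equation}
Let $v_\ell$ be the step function equal to $v(t)$ on each interval $I=[t,t^+)$
of $\G_\ell$. Then $v_\ell\to v$ pointwise in the norm of $L_1(\M)$. For
$\ell\ge1$, the difference $w_\ell=v_\ell-v_{\ell-1}$ has a constant value
$w_\ell(I)$ on each such interval. This value is either $0$ or the increment of
$v$ over the preceding interval. In particular
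$\sum_I\|w_\ell(I)\|_2^2\le J_\ell^2$.

For $0<\alpha<\frac12$ consider the seminorm
$$[w]_\alpha^2=\iint_{0<s<t}\|w(t)-w(s)\|_2^2\,d\omega_\alpha(s,t),\qquad
d\omega_\alpha=\frac{s^{2\alpha-1}\,ds\,dt}{(t-s)^{1+2\alpha}}.$$
If $I$ is an interval of $\G_\ell$, direct integration shows that the pairs
$(s,t)$ with exactly one point in $I$ have $\omega_\alpha$-measure at most
$c_\alpha2^{-\ell(1-2\alpha)}$. Hence
$$[w_\ell]_\alpha^2\le c_\alpha2^{-\ell(1-2\alpha)}J_\ell^2.$$
For $m\ge1$, the pairs with $s\in[2^k,2^{k+1})$ and $t\in[2^{k+m},2^{k+m+1})$
have measure at most $c_\alpha2^{-2\alpha m}$. Hence
$$[v_0]_\alpha^2\le c_\alpha\sum_{m\ge1}m^22^{-2\alpha m}J_0^2.$$
Choose $3\eps<1-2\alpha$. By \eqref{increments} and Fatou's lemma,
\begin{equation}\label{gagliardo}
[v]_\alpha\le[v_0]_\alpha+\sum_{\ell\ge1}[w_\ell]_\alpha
\le c_\alpha\big(\lambda\|f\|_1\big)^{\frac12}.
\end{equation}
With $t=s+r$, this is \eqref{goal} for the first family in Theorem A2.

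\medskip
\noindent\textbf{Stein's square function.} We have
$\Gamma_m=\frac1{m(m+1)}\sum_{j<m}(T^m-T^j)$, and the density of
$\omega_\alpha$ is at least $t^{-2}$. So in the discrete case
$$\sum_{m\ge1}m\,\|q\,\Gamma_mf\,q\|_2^2
\le\sum_{0\le j<m}\frac{\|v(m)-v(j)\|_2^2}{(m+1)^2}
\le[v]_{1/4}^2\lesssim\lambda\|f\|_1.$$
This completes the proof of Theorem A1.

\medskip
\noindent\textbf{Fractional derivatives.} For $0<\alpha<1$ and $f\in L_2(\M)$,
\begin{equation}\label{fractional}
A^\alpha S_tf=\frac\alpha{\Gamma(1-\alpha)}
\int_0^\infty\big(S_tf-S_{t+r}f\big)\frac{dr}{r^{1+\alpha}}.
\end{equation}
Take $0<\alpha'<\alpha<\alpha''<\frac12$ and $3\eps<1-2\alpha''$. Split the
integral at $r=t$ and apply the Cauchy-Schwarz inequality to each part. We get
$$\int_0^\infty\big\|q\,\big((tA)^\alpha S_tf\big)\,q\big\|_2^2\,\frac{dt}t
\le c\big([v]_{\alpha''}^2+[v]_{\alpha'}^2\big),$$
and \eqref{gagliardo} gives the second inequality in Theorem A2.

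\medskip
\noindent\textbf{Failure for $\alpha\ge\frac12$.} Let $S_t$ be the
Ornstein-Uhlenbeck semigroup for the standard Gaussian measure on $\R$, and put
$$h_s(x)=\exp\big(e^{-s}x-\tfrac12e^{-2s}\big),\qquad s\in\R.$$
Then $h_s\in L_2$, $\|h_s\|_1=1$ and $S_th_s=h_{s+t}$. We test on $f=h_{-n}$
and let $n\to\infty$. Uniformly for $|x|\le1$, we have $h_s\ge e^{-3/2}$ when
$s\ge0$, while $h_s$ and $\partial_sh_s$ tend to zero faster than any power of
$|s|$ as $s\to-\infty$.

So there are constants $c,s_0>0$ such that $|S_{s+r}f-S_sf|\ge c$ on $[-1,1]$
whenever $n/2\le s\le n-s_0$ and $n-s\le r\le s$. In this region
$(s/r)^{2\alpha}\ge s/r$. Hence the first square function is
$\gtrsim\sqrt{\log n}$ on $[-1,1]$.

The square of the second one is
$\int_0^\infty t^{2\alpha-1}|A^\alpha h_{t-n}|^2dt$. If $\alpha>\frac12$, it is
at least $n^{2\alpha-1}$ times the fixed nonzero function
$\int_0^1|A^\alpha h_s|^2ds$. If $\alpha=\frac12$, we use \eqref{fractional}.
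For $|x|\le1$ and $s\to-\infty$,
$$\int_0^\infty(h_{s+r}-h_s)\frac{dr}{r^{3/2}}
\ge e^{-\frac32}\int_{|s|}^\infty\frac{dr}{r^{3/2}}-O(|s|^{-1})
\gtrsim|s|^{-\frac12}.$$
The square function is again $\gtrsim\sqrt{\log n}$ on $[-1,1]$. This completes
the proof of Theorem A2. \qed

\subsection{Weighted ergodic averages}

We prove Theorem B2. Keep $q$, $v$ and $w_\ell$ as above, with $4\eps<1/p'$.
Put
$$Q_\ell=\sum_{t\in\G_\ell}|v(t^+)-v(t)|^2,\qquad
q'=q\wedge\bigwedge_{\ell\ge1}\chi_{[0,2^{4\eps\ell}\lambda^2]}(Q_\ell).$$
By \eqref{increments} and Chebyshev's inequality,
$\lambda\,\tau(\1-q')\le c_p\|f\|_1$.

Suppose that $\frac1t\int_0^t|\kappa|^p\le1$. For an interval $I$ of $\G_\ell$
let $\kappa_I=\frac1t\int_{I\cap(0,t)}\kappa$. If $I$ meets $(0,t)$, its length
is at most $2^{-\ell}t$. H\"older's inequality gives
$|\kappa_I|\le2^{-\ell/p'}$ and $\sum_I|\kappa_I|\le1$. Since
$\sum_I|w_\ell(I)|^2\le Q_\ell$, we obtain
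$$\Big\|\Big(\frac1t\int_0^t\kappa\,w_\ell\Big)q'\Big\|_\infty
\le\Big(\sum_I|\kappa_I|^2\Big)^{\frac12}\|q'Q_\ell q'\|_\infty^{\frac12}
\le2^{\ell(2\eps-\frac1{2p'})}\lambda.$$
This is summable in $\ell$, and $v_0$ contributes at most $c_\eps\lambda$ by
\eqref{increments}. The averages of $\kappa v_\ell$ converge in $L_1(\M)$ to
the average of $\kappa v$. So $q'$ satisfies the required inequality with
$c_p\lambda$ in place of $\lambda$, and we rescale $\lambda$. \qed

\subsection{Examples and further comments}

The constants above do not depend on $\M$. All the results therefore remain
valid after tensoring with the identity on another semifinite algebra.

\medskip
\noindent A. \emph{Group algebras.} Let $\psi$ be a real conditionally negative
length on a discrete group. The Fourier multipliers $e^{-t\psi}$ form a
symmetric Markov semigroup on its von Neumann algebra. Our theorems apply to it
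with no assumption on the group or on the dimension of the cocycle. The Poisson
semigroup of the free group is one example.

\medskip
\noindent B. \emph{Subordinated semigroups.} For $P_t=e^{-t\sqrt A}$, the
subordination formula gives
$$t\partial_tP_tf=\int_0^\infty\eta(s/t^2)\big(S_sf-S_{t^2}f\big)\frac{ds}s
\quad\text{with}\quad|\eta(s)|\lesssim\min(s,1/s)^{\frac12}.$$
By the Cauchy-Schwarz inequality,
$\int_0^\infty\|q(t\partial_tP_tf)q\|_2^2\frac{dt}t\lesssim[v]_{1/4}^2$. Hence
$$\|t\partial_tP_tf\|_{L_{1,\infty}(\M;L^2_{rc}(\R_+,\frac{dt}t))}
\lesssim\|f\|_1.$$
This is a noncommutative form of the time derivative part of \cite{LLL}. For
operator-valued functions on $\R^n$, it makes the weak type bound of \cite{MP}
for the radial Poisson $g$-function independent of $n$. We do not treat spatial
gradients.

\medskip
\noindent C. \emph{Pointwise convergence.} The Ces\`aro means of $(T^mf)$ of
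order $0<\gamma\le1$ are averages as in Theorem B2. Their weights are uniformly
bounded in $L_p$ mean when $p(1-\gamma)<1$. For $f\in L_1(\M)\cap\M$, the
sequence $T^mf$ converges bilaterally almost uniformly \cite[Section 6]{JX}.
Theorems B1 and B2 and the usual density argument show that, for every
$f\in L_1(\M)$, the dyadic powers $T^{2^k}f$ and the Ces\`aro means of every
order $\gamma>0$ converge in the same sense. By \cite{Or} this is false for
$\gamma=0$.

\medskip
\noindent D. \emph{What is not proved.} Mei and Parcet pose a second problem in
\cite{MP}, on the full maximal function and the usual square function of the
free Poisson semigroup. We do not settle it here. By \cite{Or} and Theorem A2,
neither $\sup_tS_tf$ nor the $g$-function of order one is of weak type $(1,1)$
for all symmetric Markov evolutions, so that problem requires information
specific to the semigroup.

\section*{Appendix A. Row and column square functions}

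The following argument is the triangular truncation of Randrianantoanina
\cite{Ra}, also used in \cite{MP}. We include it in the form needed above.

\begin{Splitting}
Let $y:\Omega\to L_1(\M)+L_2(\M)$ be measurable. Assume that for every
$\lambda>0$ there is a projection $q_\lambda$ such that
$$\lambda\,\tau(\1-q_\lambda)\le\Lambda,\qquad
\|q_\lambda yq_\lambda\|_{L_2(\mu;L_2(\M))}^2\le\Lambda\lambda.$$
Then $\|y\|_{L_{1,\infty}(\M;L^2_{rc}(\mu))}\lesssim\Lambda$.
\end{Splitting}

\begin{proof}
The projections $p_k=\bigwedge_{j\ge k}q_{2^j}$ increase with $k\in\Z$, and
$\tau(\1-p_k)\le2^{1-k}\Lambda$. Define
$$y_c=\sum_{j\in\Z}p_j\,y\,(p_j-p_{j-1}),\qquad y_r=y-y_c.$$
The terms with $j\le k$ are orthogonal pieces of $p_kyp_k$, so their sum
converges in $L_2(\mu;L_2(\M))$. The remaining terms have right support under
$\1-p_k$, so the whole series converges in measure. With norms taken in
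$L_2(\mu;L_2(\M))$, we find
$$\|y_cp_k\|^2\le\|p_kyp_k\|^2\le2^k\Lambda.$$
Also $p_ky_c=y_cp_k+p_ky(\1-p_k)$. Thus $p_ky_r=p_kyp_k-y_cp_k$ and
$\|p_ky_r\|^2\le2^{k+2}\Lambda$.

The columns $y_cp_k$ and the rows $p_ky_r$ are Cauchy in measure over
$\M\bar\otimes\mathcal B(L_2(\mu))$. Their limits define the two square
functions as measurable operators. By Chebyshev's inequality,
$$\tau\Big\{\Big(\int y_c^*y_c\,d\mu\Big)^{\frac12}>2^k\Big\}
\le\tau(\1-p_k)+4^{-k}\|y_cp_k\|^2\le3\cdot2^{-k}\Lambda.$$
The same computation applies to the row part.
\end{proof}

\end{document}
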